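# Sampling and triangulating manifolds with bounds independent of the dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed simply connected Riemannian manifold of dimension at least five is determined, up to piecewise linear homeomorphism, by the distances in a sample whose sampling radius does not depend on the dimension. If the sectional curvatures lie in $[-1,1]$ and the injectivity radius is at least $1$, a sampling radius of $10^{-4}$ suffices. In even dimensions the sample determines the diffeomorphism type. For an arbitrary fundamental group it determines the manifold up to normal cobordism. The same conclusions hold for any two closed Riemannian manifolds related by a $1.01$-bi-Lipschitz homeomorphism.

We also treat atlases with no smoothness. There is an absolute constant $\xi_0>0$ such that a closed manifold of dimension at least five with $(1+\xi_0)$-bi-Lipschitz transition functions can be triangulated, provided its fifth integral cohomology group has no element of order four.

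## 1 Introduction

We show that the sampling radius needed to determine the triangulations of a simply connected Riemannian manifold does not decrease with the dimension. To our knowledge, every earlier guarantee of this kind for abstract manifolds either concerns only the homotopy type, or has a threshold that depends on the dimension.

Our starting point is the work of Boissonnat, Dyer and Ghosh [BDG18]. They perturb a net on a Riemannian $m$-manifold until its Delaunay complex is a triangulation. This requires a sampling radius of $2^{-\Omega(m^3)}$ in units of the curvature. Their algorithm also accepts a nonsmooth atlas whose transition functions have distortion $2^{-\Omega(m^3)}$, but then they do not prove that the output triangulates the input. Two questions lie behind these bounds. How dense must a sample be before it determines the manifold? How much distortion can an atlas have and still force a triangulation to exist?

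For the homotopy type, the dimension plays no role in the first question. This was shown by Niyogi, Smale and Weinberger for submanifolds [NSW08]. For abstract manifolds it follows from Majhi's quantitative form [Maj23] of Latschev's theorem [Lat01]. A homotopy type is much coarser than a manifold, however: a single simply connected homotopy type can contain infinitely many manifolds, distinguished by their Pontryagin classes.

Finer information comes from the stability theorems that grew out of Cheeger's finiteness theorem [Che70], [Gro99, Theorem 8.19]. Fefferman, Ivanov, Kurylev, Lassas and Narayanan use them to recover the diffeomorphism type from noisy distances [FIKLN20], with constants that depend on $m$. Similarly, Shikata proved that manifolds are diffeomorphic when they are sufficiently close in the bi-Lipschitz sense [Shi66a], and gave a related criterion for smoothability [Shi66b]. Karcher's sharpening of the first result requires a bi-Lipschitz constant $1+O(m^{-1/2})$ [Kar72]; see also [KT17].

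Section 2 explains why the usual approach cannot avoid the dimension, and what replaces it. The hypotheses, the main lemmas and the theorems are in Section 3. The lemmas are proved in Section 4.

**Contributions.** Theorem 1 is a stability theorem with an absolute threshold: simply connected manifolds with matching samples are piecewise linearly (PL) homeomorphic, and diffeomorphic if the dimension is even. Theorem 2 is the corresponding dimension-free form of Shikata's theorem. Theorem 3 triangulates manifolds given by nonsmooth atlases of constant distortion.

Three restrictions remain, and we do not know whether they are necessary. Without simple connectivity we obtain a normal cobordism, and not a homeomorphism. In odd dimensions we do not exclude a connected sum with an exotic sphere that bounds a parallelisable manifold. Theorem 3 has a hypothesis on torsion. Our results concern existence and uniqueness, and we claim no efficient algorithm.

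## 2 The averaging strategy

**Almost orthogonal maps.** A positively homogeneous map $\phi$ between Euclidean spaces is *almost orthogonal* if

$$|\langle \phi(u),\phi(v)\rangle-\langle u,v\rangle|\le \tfrac1{10}|u||v| \tag{1}$$

for all $u,v$. Matching samples in two manifolds give rise to such maps between their tangent spaces. The classical arguments make the error in (1) small, and then replace $\phi$ by a nearby linear isometry.

That step cannot be made independent of the dimension [Mat02, Kal03]. Consider the following map of $\mathbb C^n$, of a type introduced by Kalton and Peck [KP79]:

$$\phi(z)_j=z_j\,(|z_j|/|z|)^{i\theta},\qquad \theta=2\pi/\log n .$$

It is $(1+O(\theta))$-bi-Lipschitz and fixes the coordinate vectors, but it sends $(1,\dots,1)$ to its negative. By symmetry, it has a best linear approximation that is a complex scalar. So its distance on the unit sphere from every linear map is at least $1$.

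**Good averages.** We therefore look only for a homotopy to a linear map. Suppose $\phi$ is odd, and let $F(v)=\mathbb E\,\phi(v+Y)$, where $Y$ is a bounded symmetric random vector with a smooth density. We call the average $F$ *good* if $|F(v)|\ge |v|/4$ for all $v$. In that case the maps $F(s\,\cdot)/s$ join the injective linear map $DF(0)$ to $\phi$, and none of them vanishes on the unit sphere.

The law of $Y$ is adapted to $\phi$. We take a random walk with steps in a finite set of test vectors, and show that $F$ is large *on average over the steps of the walk*. The estimate involves no dimension. It is a variant of Enflo's inequality on the cube [Enf69], proved with the Hoeffding–Efron–Stein decomposition [ES81]. We then shift weight towards the test vectors on which $F$ is too small, using the map from Nash's proof of the existence of equilibria [Nas51]. At a fixed point no test fails.

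**Families.** The fixed point need not depend continuously on the point of the manifold. However, the fixed point set has index one. By Dold's transfer [Dol76], a generalised cohomology class on the manifold vanishes if it vanishes near that set. The obstructions that concern us are classes of this kind. Becker and Gottlieb used a transfer in the same way to prove the Adams conjecture [BG75].

## 3 Overview and main results

All manifolds are closed and connected unless otherwise stated.

### 3.1 Topological tools

We use the following standard results.

**T1.** A fibre homotopy equivalence between the sphere bundles of two vector bundles over $B$ has a class in $[B,G/O]$. This class is zero exactly when the equivalence is stably fibre homotopic to a linear isomorphism. A spherical fibration over $B$ has a class in $[B,B(G/O)]$, additive under Whitney sum. This class is zero exactly when the fibration is stably equivalent to the sphere bundle of a vector bundle. The two groups are the terms of degree $0$ and $1$ of a generalised cohomology theory [BV73, MM79].

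**T2.** A homotopy equivalence $f:M\to N$ of smooth $m$-manifolds has *trivial normal invariant* if, together with some isomorphism of stable normal bundles covering it, it is normally cobordant to the identity of $N$. Suppose this holds, $N$ is simply connected and $m\ge5$. Then $M$ is diffeomorphic to $N\#\Sigma$, where $\Sigma$ is a homotopy sphere that bounds a parallelisable manifold [Nov64], [Bro72, Chapter II]. Such a $\Sigma$ is the standard sphere when $m$ is even [KM63]. It is always a PL sphere, by the generalised Poincaré conjecture.

**T3.** The Kirby–Siebenmann class $\mathrm{ks}\in H^4(B\mathrm{Top};\mathbb Z/2)$ is additive and vanishes on vector bundles. The fibre $G/\mathrm{Top}$ of $B\mathrm{Top}\to BG$ has fourth Postnikov section $K(\mathbb Z/2,2)\times K(\mathbb Z,4)$ [KS77, MM79].

**T4.** Let $\Theta$ be the homology cobordism group of homology $3$-spheres, with the surjective Rokhlin homomorphism $\Theta\to\mathbb Z/2$. A topological manifold $M$ of dimension at least five is homeomorphic to a simplicial complex if and only if $\mathrm{ks}(M)$ lifts to $H^4(M;\Theta)$ [GS80, Mat78].

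### 3.2 The setting and input data

A set is *$\epsilon$-dense* if every point of the manifold is at distance less than $\epsilon$ from it.

**Hypotheses 1 (Matching samples).** $M$ and $N$ are Riemannian manifolds with sectional curvatures in $[-1,1]$ and injectivity radius at least $1$. The finite families $(p_i)$ in $M$ and $(q_i)$ in $N$ have the same index set, and both are $\epsilon$-dense. They satisfy

$$|d_M(p_i,p_j)-d_N(q_i,q_j)|\le\epsilon$$

whenever one of the two distances is at most $1$.

Such samples exist whenever the Gromov–Hausdorff distance between $M$ and $N$ is less than $\epsilon/2$. For a curvature bound $\Lambda$ and an injectivity radius bound $\iota$, all lengths are measured in units of $\min\{\iota,\Lambda^{-1/2}\}$.

**Hypotheses 2 (Atlas of distortion $\xi$).** $M$ is a topological $m$-manifold with a finite atlas $\varphi_i:W_i\to\mathbb R^m$ whose transition functions are locally $(1+\xi)$-bi-Lipschitz.

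Nothing is assumed about the size of the charts or the multiplicity of the cover.

### 3.3 Outline of the analysis

The averaging is applied to mollified maps.

**Definition 1 (Admissible family).** Let $B$ be a topological manifold. Smooth odd maps $\rho_b:\mathbb R^k\to\mathbb R^l$, $b\in B$, form an *admissible family* if $\rho_b(u)$ and $D\rho_b(u)$ are continuous in $(b,u)$, and

$$|\langle\rho_b(u),\rho_b(v)\rangle-\langle u,v\rangle|\le\tfrac1{20}(1+|u|^2+|v|^2), \tag{2}$$

$$\|D\rho_b(u)\|+\|D^2\rho_b(u)\|\le C(1+|u|). \tag{3}$$

The constant $C$ is arbitrary, and may depend on the dimensions.

Fix a smooth radial probability density $\beta$ supported in the ball of radius $1/2$. Suppose $\phi$ is odd, measurable, and satisfies (1) for all $u,v$ in a set of full measure. Then $\rho=\phi*\beta$ satisfies (2): apply (1) to $u+W$ and $v+W'$, with $W,W'$ independent of density $\beta$, and take expectations. It satisfies (3) because $|\phi(u)|\le2|u|$ almost everywhere and the derivatives can be placed on $\beta$.

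The main technical result is the following.

**Lemma 2 (Good averages).** For any admissible family there exist

- a simplex $\Delta$;
- symmetric random vectors $Y_t$, $t\in\Delta$, with values in one finite subset of $\mathbb R^k$, with laws continuous in $t$, and with $\mathbb E|Y_t|^2\le1$;
- an open set $\Omega\subset B\times\Delta$,

with the following properties. The maps $F_{b,t}(v)=\mathbb E\,\rho_b(v+Y_t)$ satisfy

$$|F_{b,t}(v)|\ge|v|/4\qquad\text{for all }(b,t)\in\Omega,\ v\in\mathbb R^k.$$

The projection $p:\Omega\to B$ is onto, and $p^*$ is injective in every generalised cohomology theory.

It is proved in Sections 4.1 and 4.2. Its first consequence replaces approximation by an isometry.

**Lemma 3 (Linearisation).** Let $E,E'$ be Euclidean vector bundles of equal rank over a manifold $B$. Let $\phi:E\to E'$ be continuous, fibre preserving, and almost orthogonal on each fibre. Then $\phi/|\phi|$ is a fibre homotopy equivalence of the sphere bundles, and its class in $[B,G/O]$ is zero.

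The next lemma shows that the normal invariant can be read off at any scale at which a map separates points.

**Lemma 4 (Normal invariant at a finite scale).** Let $f:M\to N$ be a homotopy equivalence of Riemannian manifolds, and let $0<r<\operatorname{inj}M$. Suppose that $d(f(x),f(y))<\operatorname{inj}N$ when $d(x,y)\le r$, and that $f(x)\ne f(y)$ when $d(x,y)\ge r$. Define a positively homogeneous map $\phi:TM\to f^*TN$ by

$$\phi_x(u)=r^{-1}\exp_{f(x)}^{-1}f(\exp_x ru),\qquad |u|=1. \tag{4}$$

If $\phi$ induces a fibre homotopy equivalence with zero class in $[M,G/O]$, then $f$ has trivial normal invariant.

For a nonsmooth atlas there is no vector bundle to start from. Lemma 2 produces one.

**Lemma 5 (Linear tangent spheres).** There is an absolute constant $\xi_0>0$ with the following property. If Hypotheses 2 hold with $\xi\le\xi_0$, then the spherical fibration of the tangent microbundle of $M$ is stably equivalent to the sphere bundle of a vector bundle.

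### 3.4 The Riemannian setting

**Theorem 1 (Samples of constant radius).** Suppose Hypotheses 1 hold with $\epsilon\le10^{-4}$. Then $M$ and $N$ have the same dimension $m$, and:

1. There is a homotopy equivalence $f:M\to N$ with trivial normal invariant. In particular, $f$ preserves the stable tangent bundle and the integral Pontryagin classes, and $M\times\mathbb R^{m+2}$ is diffeomorphic to $N\times\mathbb R^{m+2}$.
2. If $N$ is simply connected and $m\ge5$, then $M$ and $N$ are PL homeomorphic, so their smooth triangulations have isomorphic subdivisions. They are diffeomorphic if $m$ is even. If $m$ is odd, $M$ is diffeomorphic to $N\#\Sigma$ for a homotopy sphere $\Sigma$ bounding a parallelisable manifold.

*Proof.* Take a partition of unity $(\chi_i)$ subordinate to the balls $B(p_i,\epsilon)$, and call $i$ *active* at $x$ if $\chi_i(x)>0$. The points $q_i$ with $i$ active at $x$ are within $3\epsilon$ of each other. Let $f(x)$ be their Riemannian centre of mass with weights $\chi_i(x)$ [Kar77]. Balls of radius less than $1/2$ are convex, so $f$ is well defined and continuous, and $d(f(x),q_i)\le3\epsilon$ for every active $i$. Passing through active sample points gives

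$$|d(f(x),f(y))-d(x,y)|\le9\epsilon \tag{5}$$

whenever one of the two distances is at most $1/2$.

Construct $g:N\to M$ in the same way. If $i$ is active at $x$ and $j$ is active at $f(x)$, then $d(q_i,q_j)\le4\epsilon$. Hence $d(p_i,p_j)\le5\epsilon$ and $d(gf(x),x)\le9\epsilon$. Thus $gf$ is homotopic to the identity along short geodesics, and so is $fg$. Therefore $f$ is a homotopy equivalence, and the dimensions agree.

By (5), the metric assumptions of Lemma 4 hold with $r=1/10$. By the Rauch comparison theorem, an exponential map changes distances in the ball of radius $0.101$ by a factor in $[0.998,1.002]$, and hence by less than $5\cdot10^{-4}$. For unit vectors $u,v\in T_xM$, the map (4) therefore satisfies

$$\big||\phi_x(u)|-1\big|\le0.01,\qquad \big||\phi_x(u)-\phi_x(v)|-|u-v|\big|\le0.02 .$$

Polarisation gives

$$|\langle\phi_x(u),\phi_x(v)\rangle-\langle u,v\rangle|\le\tfrac12(2\cdot0.0201+0.0804)<\tfrac1{10}.$$

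Lemmas 3 and 4 now show that $f$ has trivial normal invariant. The statement about products is Mazur's theorem on stably tangential homotopy equivalences [Maz61]. Part 2 follows from T2. ∎

**Theorem 2 (Bi-Lipschitz stability).** Let $f:M\to N$ be a $1.01$-bi-Lipschitz homeomorphism between Riemannian manifolds, with no assumption on curvature or injectivity radius. Then $f$ has trivial normal invariant, and all the conclusions of Theorem 1 hold.

*Proof.* The metric assumptions of Lemma 4 hold for all small $r$. As $r\to0$, the map (4) changes the distances between $0$ and unit vectors, and between pairs of unit vectors, by a factor of at most $1.01+o(1)$. The error in the inner product of unit vectors is then at most $3(1.01^2-1)+o(1)<1/10$. Apply Lemmas 3 and 4. ∎

For example, let $\Sigma$ be an exotic sphere of even dimension at least six. No metric on $\Sigma$ is $1.01$-bi-Lipschitz to any metric on the standard sphere.

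**A finiteness theorem.** Consider the simply connected manifolds, of all dimensions at least five, that satisfy the curvature and injectivity radius bounds of Hypotheses 1 and have a $10^{-4}$-dense set of $n$ points. Record each distance in the sample, truncated at $2$ and rounded down to a multiple of $10^{-4}$. By Theorem 1, this table determines the PL type. There are therefore at most $20001^{n(n-1)/2}$ such PL types in all dimensions together.

### 3.5 The nonsmooth setting

**Theorem 3 (Triangulation at constant distortion).** Suppose Hypotheses 2 hold with $\xi\le\xi_0$ and $m\ge5$. Then $\mathrm{ks}(M)$ lifts to $H^4(M;\mathbb Z/4)$. If $H^5(M;\mathbb Z)$ has no element of order four, then $M$ is homeomorphic to a simplicial complex.

*Proof.* By Lemma 5, the tangent microbundle minus some vector bundle is stably fibre homotopically trivial. This difference lifts to a map $M\to G/\mathrm{Top}$, and its Kirby–Siebenmann class is $\mathrm{ks}(M)$.

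By T3, $H^4(G/\mathrm{Top};\mathbb Z/2)$ is spanned by the reduction of an integral class and the square of a class of degree two. The latter is the reduction of a Pontryagin square. So $\mathrm{ks}(M)$ is the reduction of some $c\in H^4(M;\mathbb Z/4)$.

Let $b\in H^5(M;\mathbb Z)$ be the integral Bockstein of $c$. Then $4b=0$, and the integral Bockstein of $\mathrm{ks}(M)$ is $2b$. If there is no element of order four, then $2b=0$ and $\mathrm{ks}(M)$ has an integral lift. Map $\mathbb Z$ to $\Theta$ by sending $1$ to the Poincaré sphere, and apply T4. ∎

The triangulation is not asserted to be combinatorial.

Apart from the value of $\xi_0$, the bound on the distortion is best possible. Let $X$ be a non-triangulable $5$-manifold [Man16]. It has a finite atlas of finite distortion [Sul79]. For $n\ge6$, the manifolds $X\times S^n$ have atlases whose distortion is bounded independently of $n$, and their fifth cohomology $H^5(X;\mathbb Z)$ has no element of order four. None of them is triangulable, since a lift as in T4 would restrict to one on $X$.

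## 4 Details of the analysis

### 4.1 The mean slope of an average

Let $v_1,\dots,v_D\in\mathbb R^k$ be nonzero test vectors, and let $n\ge\max_j|v_j|^{-2}$ be an integer. Write $\Delta\subset\mathbb R^D$ for the simplex of probability vectors.

For $t\in\Delta$, let $Z_1,\dots,Z_n$ be independent random vectors. Each takes the values $v_j$ and $-v_j$ with probability $t_j/(2n|v_j|^2)$ apiece, and is zero otherwise. Then $\mathbb E|Z_i|^2=1/n$. Put

$$Y_t=Z_1+\dots+Z_{n-1}. \tag{6}$$

**Lemma 6 (Mean slope).** If $\rho$ is odd and satisfies (2), then $F(v)=\mathbb E\,\rho(v+Y_t)$ satisfies

$$\sum_j t_j\,\frac{|F(v_j)|^2}{|v_j|^2}\ge\frac14 .$$

*Proof.* Let $X=Z_1+\dots+Z_n$. Write $\rho(X)=\sum_S\rho_S$ for the orthogonal Efron–Stein decomposition. Here $S\subset\{1,\dots,n\}$, and $\rho_S$ depends only on the $Z_i$ with $i\in S$ and has mean zero in each of them. Put $w_s=\sum_{|S|=s}\mathbb E|\rho_S|^2$.

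Since $\rho$ is odd, $w_0=0$ and $\rho_{\{i\}}=F(Z_i)$. Since $F$ is also odd, the sum in the statement is $n\,\mathbb E|F(Z_1)|^2=w_1$.

Obtain $X'$ from $X$ by resampling each $Z_i$ independently with probability $1/2$. Then

$$\mathbb E|X|^2=\mathbb E|X'|^2=1,\qquad \mathbb E\langle X,X'\rangle=\tfrac12,\qquad \mathbb E\langle\rho(X),\rho(X')\rangle=\sum_s2^{-s}w_s .$$

Applying (2) to $(X,X)$ and to $(X,X')$ gives

$$\sum_s w_s\le\tfrac{23}{20},\qquad \sum_s2^{-s}w_s\ge\tfrac7{20}.$$

Finally $4\sum_s2^{-s}w_s\le w_1+\sum_sw_s$, so $w_1\ge\frac{28}{20}-\frac{23}{20}=\frac14$. ∎

### 4.2 Fixed points and transfer

We need the following case of Dold's theorem [Dol76], and include its short proof.

**Lemma 7 (Transfer).** Let $T:B\times\Delta\to\Delta$ be continuous, and let $\Omega\subset B\times\Delta$ be an open set containing $\mathrm{Fix}=\{(b,t):T(b,t)=t\}$. Then $p:\Omega\to B$ is onto, and $p^*$ is injective in every generalised cohomology theory $h$.

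*Proof.* Surjectivity is Brouwer's theorem. Let $\pi:\mathbb R^D\to\Delta$ be a retraction, and put

$$X=B\times\mathbb R^D,\qquad U=(1\times\pi)^{-1}\Omega,\qquad g(b,t)=t-T(b,\pi(t)).$$

The zero set of $g$ is $\mathrm{Fix}$. Given $\alpha\in h^j(B)$, let $\sigma\alpha\in h^{j+D}(X,X\setminus(B\times0))$ be its suspension. Let $\tilde\alpha\in h^{j+D}(X,X\setminus\mathrm{Fix})$ be the pullback of $\sigma\alpha$ by $G(b,t)=(b,g(b,t))$.

Suppose $p^*\alpha=0$. Then the pullback $\alpha_U$ of $\alpha$ to $U$ vanishes. The restriction of $\tilde\alpha$ to $(U,U\setminus\mathrm{Fix})$ is the pullback of the suspension of $\alpha_U$ by $u\mapsto(u,g(u))$, so it vanishes too. By excision, $\tilde\alpha=0$.

On the other hand, for large $R$ the map of pairs

$$G:(X,B\times\{|t|>R\})\to(X,X\setminus(B\times0))$$

is linearly homotopic to the inclusion. It therefore induces an isomorphism, which takes $\sigma\alpha$ to a restriction of $\tilde\alpha$. Hence $\sigma\alpha=0$, and $\alpha=0$. ∎

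*Proof of Lemma 2.* We first reduce goodness to finitely many tests. Let $Y$ be any finitely valued symmetric random vector with $\mathbb E|Y|^2\le1$, and let $F(v)=\mathbb E\,\rho_b(v+Y)$. If $Y'$ is an independent copy of $Y$, then (2) gives

$$|F(v)|^2=\mathbb E\langle\rho_b(v+Y),\rho_b(v+Y')\rangle\ge\tfrac9{10}|v|^2-\tfrac3{20}.$$

Thus $|F(v)|\ge|v|/4$ holds automatically when $|v|\ge1$.

On the unit ball, (3) bounds $\|DF\|$ and $\|D^2F\|$ by $3C$. Also $F(0)=0$. So the map

$$(s,w)\mapsto \frac{F(sw)}s=\int_0^1DF(\theta sw)\,w\,d\theta,\qquad 0<s\le1,\quad |w|=1,$$

is $3C$-Lipschitz in each variable. Choose finitely many pairs $(s_j,w_j)$ so that every $(s,w)$ satisfies $|s-s_j|+|w-w_j|\le1/(36C)$ for some $j$, and put $v_j=s_jw_j$. This choice depends on neither $b$ nor $Y$. If $|F(v_j)|>|v_j|/3$ for all $j$, then $|F(v)|\ge|v|/4$ for all $v$.

Define $Y_t$ by (6) with these test vectors, and set

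$$a_j(b,t)=\frac{|F_{b,t}(v_j)|^2}{|v_j|^2},\qquad \Omega=\{(b,t):a_j(b,t)>\tfrac19\text{ for all }j\}.$$

The averages are good on $\Omega$. Now define

$$c_j=\max\{\tfrac14-a_j,0\},\qquad T(b,t)_j=\frac{t_j+c_j}{1+\sum_ic_i}.$$

At a fixed point, $c_j=t_j\sum_ic_i$ for all $j$. If $\sum_ic_i>0$, then $a_j<1/4$ whenever $t_j>0$, which contradicts Lemma 6. So at a fixed point all the $a_j$ are at least $1/4$. Thus $\Omega$ contains the fixed point set, and Lemma 7 applies. ∎

### 4.3 Linearisation

*Proof of Lemma 3.* The maps $(1-s)\phi(u)-s\phi(-u)$, $0\le s\le1/2$, are all almost orthogonal, by bilinearity. So we may assume that $\phi$ is odd. Adding the identity of a bundle complementary to $E$ preserves (1), so we may also assume that $E=B\times\mathbb R^k$. Embed $E'$ isometrically in $B\times\mathbb R^l$.

The family $\rho_b=\phi_b*\beta$ is admissible. Take $\Omega$ and $F_{b,t}$ from Lemma 2. For $(b,t)\in\Omega$, the maps

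$$v\mapsto F_{b,t}(sv)/s,\qquad 0<s<\infty,$$

send the unit sphere into $E'_b\setminus0$.

They extend continuously to $s=0$ as $DF_{b,t}(0)$. This linear map is injective, and so it is an isomorphism onto $E'_b$. They extend continuously to $s=\infty$ as $\phi_b$, because

$$F_{b,t}(sv)/s=\mathbb E\,\phi_b\big(v+(Y_t+W)/s\big),$$

where $W$ has density $\beta$, and $Y_t+W$ is uniformly bounded.

Thus $p^*\phi$ is fibre homotopic to a linear isomorphism. Since $p$ is onto, each $\phi_b$ has degree $\pm1$, and $\phi$ induces a fibre homotopy equivalence. Its class lies in the kernel of $p^*$, which is zero by T1 and Lemma 2. ∎

### 4.4 The normal invariant

*Proof of Lemma 4.* For a vector space $V$, write $S^V$ for its one-point compactification. We identify it radially with any closed disc about the origin modulo its boundary. Define $\delta_M(x,y)\in S^{T_xM}$ to be $-\exp_x^{-1}y$ in the disc of radius $r$ when $d(x,y)\le r$, and the base point otherwise. Define $\delta_N$ in the same way, with a radius smaller than both $\operatorname{inj}N$ and

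$$\min\{d(f(x),f(y)):d(x,y)\ge r\}.$$

Then $\delta_N(f(x),f(y))=\psi_x(\delta_M(x,y))$ for a fibrewise map $\psi:S^{TM}\to S^{f^*TN}$. A linear homotopy relative to the boundary of each disc deforms $\psi$ to the compactification of $u\mapsto-\phi(-u)$. By assumption and T1, $\psi$ is therefore stably fibre homotopic to a stable linear isomorphism $A:TM\to f^*TN$.

Embed $M$ and $N$ in $\mathbb R^n$ with $n$ large. Let $M^\nu$ be the Thom space of the normal bundle $\nu_M$, and let $c_M:S^n\to M^\nu$ be the Pontryagin–Thom collapse. Consider the pairing

$$D_M:M^\nu\wedge M_+\to S^n,\qquad (x,v;y)\mapsto v+\delta_M(x,y).$$

It is homotopic to Atiyah's duality pairing, given by $(x+v)-y$ [Ati61]. It identifies the stable homotopy group $\pi_n^s(M^\nu)$ with the stable cohomotopy group $\pi^0_s(M_+)$, and under this identification $c_M$ corresponds to $1$. The same holds for $N$.

Choose an isomorphism $A':\nu_M\to f^*\nu_N$ such that $A\oplus A'$ is stably homotopic to the identity of the trivial bundle. Let $\hat f:M^\nu\to N^\nu$ be the induced map. The first paragraph shows that, stably,

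$$D_N\circ(\hat f\wedge f)\simeq D_M .$$

So $\hat f\circ c_M$ corresponds to a class $\alpha\in\pi^0_s(N_+)$ with $f^*\alpha=1$. Since $f$ is a homotopy equivalence, $\alpha=1$. Hence $\hat f\circ c_M$ is stably homotopic to $c_N$. Making this homotopy transverse to the zero section gives a normal cobordism from $(f,A')$ to the identity of $N$. ∎

### 4.5 The tangent spheres of a nonsmooth atlas

We encode the tangent sphere at each point by a function that resembles a nondegenerate quadratic form. After averaging, the function has a single critical point, and its Hessian supplies a vector bundle. Describing spherical fibrations in this way is the idea behind Waldhausen's tubes [Wal82]; see [AACK25] for a recent application to normal invariants.

Assume Hypotheses 2 with $0<\xi<1$. In this section $o(1)$ denotes a quantity whose norm is bounded by a function of $\xi$ alone that tends to zero with $\xi$.

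Choose continuous functions $\lambda_i\ge0$, compactly supported in $W_i$, with $\sum_i\lambda_i^2=1$. Call $i$ *active* at $x$ if $\lambda_i(x)>0$. By compactness, the diagonal of $M\times M$ has a compact neighbourhood $\mathcal N$ with the following property: each slice $\mathcal N_x$ lies in all the charts active at $x$, and the transitions between these charts are $(1+\xi)$-bi-Lipschitz on it. On $\mathcal N$ define

$$\Psi_x(y)=\big(\lambda_i(x)(\varphi_i(y)-\varphi_i(x))\big)_i\in\mathbb R^k,$$

where $k$ is $m$ times the number of charts. For each active $i$, the distances $|\Psi_x(y)-\Psi_x(y')|$ and $|\varphi_i(y)-\varphi_i(y')|$ agree to within a factor $1+\xi$.

By Kister's theorem [Kis64], $\mathcal N$ contains an open neighbourhood $\tau$ of the diagonal that is an $\mathbb R^m$-bundle over the first factor. Its fibrewise compactification $\tau^+$ represents the stable tangent spherical fibration. Multiply all the charts by one large constant, so that $\tau$ contains the set $\{|\Psi|\le2\}$.

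Let $\theta:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,1]$ and to $0$ on $[1+\xi,\infty)$. Put $e_x(y)=\theta(|\Psi_x(y)|)\Psi_x(y)$, extended by zero to all $y\in M$. Define

$$s_x(z)=\max_{y\in M}|\langle z,e_x(y)\rangle|,\qquad q_x(z)=s_x(z)^2-\tfrac12|z|^2 .$$

These functions are continuous in $(x,z)$, and are even and locally Lipschitz in $z$.

For fixed $x$, choose an active $i$. Put $u(y)=\theta(|\Psi_x(y)|)(\varphi_i(y)-\varphi_i(x))$, also extended by zero, and drop the subscript $x$. The set $u(M)\subset\mathbb R^m$ lies between two balls about the origin of radius $1+o(1)$. By polarisation,

$$\langle e(y),e(y')\rangle=\langle u(y),u(y')\rangle+o(1). \tag{7}$$

**Lemma 8 (An approximate reflection).** There is a continuous, positively homogeneous map $a:\mathbb R^k\to\mathbb R^m$ with

$$|a(z)|=s(z)+o(1)|z|,\qquad a(e(y))=u(y)+o(1). \tag{8}$$

Moreover, at all points $z,z'$ where $q$ is differentiable,

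$$\langle\nabla q(z),\nabla q(z')\rangle=\langle z,z'\rangle+o(1)|z||z'|. \tag{9}$$

*Proof.* Let $\kappa$ be a signed measure on $M$ of total variation at most $1$, with $\int u\,d\kappa=0$. Integrating (7) against $\kappa\otimes\kappa$ gives $\int e\,d\kappa=o(1)$. By the Hahn–Banach theorem in $C(M)$, every unit vector $z$ therefore admits a vector $a(z)\in\mathbb R^m$ with

$$\langle z,e(y)\rangle=\langle a(z),u(y)\rangle+o(1)\qquad\text{for all }y. \tag{10}$$

This condition is convex in $a(z)$ and, after enlarging the error, persists for nearby $z$. A partition of unity on the sphere makes $a$ continuous, and we extend it homogeneously. Since $u(M)$ is nearly the unit ball, (10) and (7) give (8).

Let $z$ be a unit vector at which $q$ is differentiable, and let $y_0$ attain the maximum that defines $s(z)$. Then

$$\nabla q(z)=2P(z)-z,\qquad\text{where }P(z)=\langle z,e(y_0)\rangle\,e(y_0).$$

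Write $a=a(z)$ and $u_0=u(y_0)$. We have $\langle a,u_0\rangle^2=|a|^2+o(1)$ and $|u_0|\le1+o(1)$. Hence

$$|a-\langle a,u_0\rangle u_0|^2=|a|^2-(2-|u_0|^2)\langle a,u_0\rangle^2=o(1).$$

By (7) and (10), it follows that $\langle z-P(z),e(y)\rangle=o(1)$ for all $y$. If $z'$ is another such unit vector, then $P(z')$ is a bounded multiple of some $e(y)$. Therefore

$$\langle\nabla q(z),\nabla q(z')\rangle-\langle z,z'\rangle=-2\langle z-P(z),P(z')\rangle-2\langle z'-P(z'),P(z)\rangle=o(1).$$

Homogeneity gives (9). ∎

*Proof of Lemma 5.* Choose $\xi_0$ so that the terms $o(1)$ in (8) and (9) have norm at most $1/10$. Then $\rho_x=\nabla(q_x*\beta)$ is an admissible family over $M$. Take $\Omega$ from Lemma 2. For $\omega=(x,t)\in\Omega$, put

$$Q_\omega(z)=\mathbb E\big[(q_x*\beta)(z+Y_t)-(q_x*\beta)(Y_t)\big].$$

Its gradient is $F_{x,t}$. Thus, with a constant $C'$ independent of $\omega$,

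$$\tfrac14|z|\le|\nabla Q_\omega(z)|\le C'(1+|z|),\qquad |Q_\omega(z)-q_x(z)|\le C'(1+|z|). \tag{11}$$

The only critical point of $Q_\omega$ is the origin, and the eigenvalues of the Hessian there have modulus at least $1/4$. The negative eigenspaces form a vector bundle $V$ over $\Omega$.

We will construct a fibrewise map $p^*\tau^+\wedge S^V\to S^k$ of degree $\pm1$ on each fibre. It follows that $p^*\tau^+$ has zero class in $[\Omega,B(G/O)]$. Since $p^*$ is injective, T1 then proves the lemma.

*Construction of the map.* Write $K_x=\{y:|\Psi_x(y)|\le1\}$ and $\partial K_x=\{y:|\Psi_x(y)|=1\}$. We make four choices, each independent of $\omega$.

1. Choose $L>0$ so large that $Q_\omega(z)\ge L$ implies $|z|\ge3$ and $s_x(z)\ge|z|/2$. This is possible by (11). By (8), it also implies $|a(z)|\ge1$.
2. Choose $R\ge2$ so that $Q_\omega(Re_x(y))\ge L$ for $y\in\partial K_x$. This is possible by (11), since $q_x(Re_x(y))\ge R^2/2$ for such $y$.
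3. Choose $\delta>0$ so that $Q_\omega(w)\le-|w|^2/16$ on the disc $D_\omega\subset V_\omega$ of radius $\delta$. This is possible because (3) bounds the third derivatives of $Q_\omega$ on the unit ball.
4. Let $\gamma_T$ be the flow of $-\nabla Q_\omega$, which is complete by (11). Trajectories starting on $\partial D_\omega$ stay in $\{Q_\omega\le-\delta^2/16\}$, and so stay uniformly away from the origin. Hence $Q_\omega$ decreases along them at a uniformly positive rate. Choose $T$ so that they remain outside the ball of radius $R+1$ from time $T$ on.

Now define

$$\Phi_\omega(y,w)=Re_x(y)-\gamma_T(w),\qquad y\in K_x,\ w\in D_\omega .$$

If $w\in\partial D_\omega$, then $|\Phi_\omega|\ge1$. If $y\in\partial K_x$, then $Q_\omega(Re_x(y))\ge L$ while $Q_\omega(\gamma_T(w))\le0$. In that case (11) gives $|\Phi_\omega|\ge c$, for some $c\in(0,1]$ independent of $\omega$. Sending the complement of $K_x$ to the base point, we obtain maps

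$$\Phi_\omega:\tau_x^+\wedge S^{V_\omega}\to\mathbb R^k/\{|z|\ge c\}=S^k$$

that depend continuously on $\omega$.

*The degree.* Fix $\omega$, and put $A=\{Q_\omega\ge L\}$. By (11), $Q_\omega$ satisfies the Palais–Smale condition. Morse theory shows that $H_*(\mathbb R^k,A)$ is a single copy of $\mathbb Z$, in degree $k-\dim V_\omega$. A generator is the disc $D'$ obtained by flowing a small disc in the positive eigenspace upwards. We have $Q_\omega>0$ on $D'\setminus0$.

The map $Re_x$ on $K_x$, followed by $a$, induces

$$\tau_x^+\longrightarrow\mathbb R^k/A\longrightarrow\mathbb R^m/\{|v|\ge1\}.$$

By (8), the composite is linearly homotopic to the map induced by $Ru$. That map is the collapse onto a coordinate ball, and has degree $\pm1$. Hence $k-\dim V_\omega=m$, and the first arrow takes the fundamental class of $\tau_x^+$ to $\pm[D']$.

The degree of $\Phi_\omega$ is the intersection number of this cycle with the disc $\gamma_T(D_\omega)$, which is disjoint from $A$. The degree does not change when $T$ increases. For large $T$, the boundary of the disc avoids a given compact homology, relative to $A$, between the cycle and $\pm D'$. So we may replace the cycle by $\pm D'$.

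Since $Q_\omega\le0$ on $\gamma_T(D_\omega)$, the two discs meet only at the origin. Their tangent spaces there are the positive and negative eigenspaces of the Hessian, so the intersection is transverse. The degree is $\pm1$. ∎
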